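\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\head}[1]{\medskip\noindent{\bfseries #1}\ }
\newcommand{\step}[1]{\medskip\noindent{\em #1}\ }
\newcommand{\Seg}{\operatorname{Seg}}
\newcommand{\Cub}{\operatorname{Cub}}

\title{Lower envelopes of segments and of cubic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the lower envelope of $n$ line segments in the plane can
have $2n\alpha(n)-O(n)$ pieces, where $\alpha$ is the inverse Ackermann
function. This doubles the leading term given by the construction of
Wiernik and Sharir, and matches the upper bound for Davenport--Schinzel
sequences of order three to within $O(n)$. We also construct $n$ cubic
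polynomials whose lower envelope has $n\alpha(n)-O(n)$ pieces, so the
maximum for cubics is $\Theta(n\alpha(n))$. As an application, every
linear differential equation of order four has families of solutions
with superlinear lower envelopes.
\end{abstract}

\maketitle

\section{Introduction}

The number of pieces in the pointwise minimum of $n$ functions is
usually bounded by forgetting the functions and keeping only the order
in which they appear. The resulting problem about sequences has been
solved very precisely. Much less is known about which simple functions
produce the longest sequences.

In this paper we treat the two most basic families for which the
combinatorial bound is not linear: line segments and cubic polynomials.
For segments we show that it is correct up to a linear term, and for
cubics that it is correct up to a constant factor.

\smallskip

Consider a finite family of continuous real functions, each defined on
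an interval. Its \emph{lower envelope} is the pointwise minimum. The
\emph{complexity} of the envelope is the greatest $r$ for which there
are points $t_1<\dots<t_r$ such that a single function is lowest at each
$t_i$, and the lowest functions at consecutive points are different. We
regard a non-vertical segment as a linear function on a compact
interval, and we call a polynomial of degree at most three a
\emph{cubic}. Let $\Seg(n)$ and $\Cub(n)$ be the greatest complexity of
the envelope of $n$ segments and of $n$ cubics.

In either family, the list of lowest functions has no subsequence
$a,b,a,b,a$ with $a\ne b$. It is therefore a \emph{Davenport--Schinzel
sequence of order three}. The greatest length $\lambda_3(n)$ of such a
sequence on $n$ letters satisfies
\begin{equation}\label{eq:upper}
\lambda_3(n)=2n\alpha(n)+O(n)
\end{equation}
by \cite[Thm.~1.1]{Pettie}, where $\alpha$ is the inverse Ackermann
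function. Our first theorem says that straight segments attain this
bound.

\begin{theorem}\label{thm:segments}
We have $\Seg(n)=2n\alpha(n)+O(n)$.
\end{theorem}

The best previous lower bound was $n\alpha(n)-O(n)$. Our second theorem
concerns functions that have no endpoints.

\begin{theorem}\label{thm:cubics}
We have $\Cub(n)\ge n\alpha(n)-O(n)$. In particular
$\Cub(n)=\Theta(n\alpha(n))$.
\end{theorem}

The envelope of $n$ quadratics has complexity at most $2n-1$, so three
is the least degree in which envelopes of polynomials can be
superlinear. We do not determine the leading constant for cubics: our
lower bound and \eqref{eq:upper} differ by a factor of two.

\head{Outline of the proof of Theorem~\ref{thm:segments}.}
In Shor's version of the Wiernik--Sharir construction, segments are
grouped into \emph{fans} that share a left endpoint. One round of the
construction replaces this endpoint by a tiny copy of a second
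configuration, and attaches the segments of the fan to different fans of
the copy. Just beyond the copy these segments cross, and each appears on
the envelope one more time. Each round raises the size of the
configuration by one level of the Ackermann hierarchy.

We operate on both ends of every segment in the same round. A copy
placed at a left endpoint receives new segments only in its left fans,
so left and right fans cannot be kept the same size. We therefore use
their sizes $a$ and $b$ as separate parameters, and build type $(a,b)$
from copies of types $(a-1,b)$ and $(a,b-1)$. This double recursion
still costs one level of the hierarchy, and it gives each segment two
new appearances.

\head{Outline of the proof of Theorem~\ref{thm:cubics}.}
For $t>0$, division by $t$ turns a cubic into
$$\frac{a_0}{t}+(a_1+a_2t)+a_3t^2 .$$
This is a line together with two terms that can serve as its left and
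right endpoints. The difficulty is that a copy can no longer be shrunk
to a point. A cubic term that lifts a tiny copy off the envelope on its
right would push it far below the envelope on its left.

We instead place the copies in long, disjoint intervals of the
logarithmic scale. Seen from one copy, all earlier copies are then close
to $t=0$, where a constant term keeps it out of the way. To fit a copy
to a fan in this setting we must know the slopes of the fan in advance.
The induction accordingly produces configurations in which all fans have
approximately the same prescribed slopes relative to their base curves.

\head{Linear differential equations.}
Davenport and Schinzel introduced their sequences in order to study the
envelope of $n$ solutions of a linear differential equation \cite{DS}.
Theorem~\ref{thm:cubics} applies directly in that setting.

\begin{theorem}\label{thm:ode}
Let $y^{(4)}+p_3y'''+p_2y''+p_1y'+p_0y=0$ be an equation with continuous
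real coefficients on an open interval. For every $n$ it has $n$
solutions whose lower envelope has complexity at least
$\Cub(n)\ge n\alpha(n)-O(n)$.
\end{theorem}

\head{History and references.}
Hart and Sharir \cite{HS} proved that
$\lambda_3(n)=\Theta(n\alpha(n))$. Their recursion underlies both of our
constructions. The constant $2$ in \eqref{eq:upper} is due to Klazar
\cite{Klazar} for the upper bound and to Nivasch \cite{Nivasch} for the
lower bound. Pettie \cite{Pettie} obtained the linear error term in the
upper bound.

Wiernik and Sharir \cite{WS} realized the Hart--Sharir sequences by
segments. Shor's simpler construction is presented in \cite{SA} and
\cite[Ch.~7]{Matousek}, and Lemma~\ref{lem:surgery} below is a form of
its inductive step. The idea of gaining a factor of two from the first
and last occurrences of each letter is Nivasch's \cite{Nivasch}. In
\cite[\S1.3]{Nivasch:zone} he records as open the question whether his
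longer sequences can be realized by segments. We do not realize those
particular sequences. We realize others of the same length up to $O(n)$.

For polynomials, Shor obtained complexity $\Omega(n\alpha(n))$ in degree
four; see \cite{AS}. To our knowledge no superlinear example was known
in degree three.

\head{Plan of the paper.}
Section~\ref{sec:prelim} reduces both lower bounds to the construction
of one family for each level of the Ackermann hierarchy. We build the
families of segments in Section~\ref{sec:segments} and the families of
cubics in Section~\ref{sec:cubics}. Theorem~\ref{thm:ode} is proved in
Section~\ref{sec:ode}.

\section{Visits and the Ackermann hierarchy}\label{sec:prelim}

Fix a finite family of segments or of cubics. Let $f$ be one of its
functions, and let $t$ be a point in the domain of $f$ that is not an
endpoint of the domain of any function in the family. We say that $f$ is
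\emph{exposed} at $t$ if it is strictly below every other function
defined there. It is \emph{covered} at $t$ if some other function is
strictly below it.

We say that $f$ makes $r$ \emph{visits} if there are points
$$t_1<t_1'<t_2<\dots<t_{r-1}'<t_r$$
such that $f$ is exposed at each $t_i$ and covered at each $t_i'$. We
call these points \emph{marks}. They are described by finitely many
strict inequalities, so they survive small perturbations of the family.

\begin{lem}\label{lem:copies}
Suppose that in a family of $n_0$ segments, $M$ of the segments make $r$
visits each. Then $\Seg(n)\ge rM\lfloor n/n_0\rfloor$ for all $n$. The
same holds for cubics and $\Cub(n)$.
\end{lem}

\head{Proof:}
We first combine $\lfloor n/n_0\rfloor$ copies of the family, keeping
their marks. Copies of a family of segments can be placed over disjoint
intervals. For cubics, an affine change of variable puts the marks in
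$[-1/4,1/4]$. Let the $j$th copy consist of the functions
$$(t-j)^2+\epsilon f(t-j).$$
For small $\epsilon>0$, the $j$th copy lies below all the others on
$[j-1/4,j+1/4]$. In both cases, add functions high enough not to affect
any mark until there are $n$ in total.

Perturb so that any two functions agree at only finitely many points.
Near a mark where $f$ is covered there is then a point where another
function is exposed. List these points and the marks of exposure in
increasing order, and label each by the exposed function. No two of the
$rM\lfloor n/n_0\rfloor$ marks of exposure belong to the same run of
equal labels. Choosing one point from each run proves the bound.
\qed

\head{Ackermann's function.}
For positive integers $x$, let $A_1(x)=2x$. For $k\ge2$ let
$$A_k(1)=2,\qquad A_k(x+1)=A_{k-1}(A_k(x)).$$
Thus $A_2(x)=2^x$. The numbers $A_k(x)$ are nondecreasing in both
variables, and $A_k(x+1)\ge 2A_k(x)$ for $k\ge2$. We put
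$$\alpha(n)=\min\{k: A_k(k)\ge n\}.$$
The other customary definitions change $\alpha$ by a bounded amount,
which does not affect our statements.

Fix an integer $h\ge5$. The sizes of both constructions will be bounded
by the numbers $F_k(m)$, where $F_0(m)=m$ and, for $k\ge1$,
\begin{equation}\label{eq:F}
F_k(0)=h,\qquad F_k(m)=x\,F_{k-1}(2x)\quad\text{with } x=F_k(m-1).
\end{equation}
They are nondecreasing in $m$.

\begin{lem}\label{lem:size}
For all $k,m\ge0$ we have $F_k(m)^2\le A_{k+2}(m+h)$.
\end{lem}

\head{Proof:}
The cases $k=0$ and $m=0$ follow from $m^2\le2^{m+h}$ and $h^2\le2^h$.
Otherwise let $x=F_k(m-1)$, so that $x\ge h\ge5$. Then
$x^2-(2x+h)\ge2x$ and $x^2\le 2^{2x}$. By induction on $k$ and then on
$m$,
$$F_k(m)^2\le x^2A_{k+1}(2x+h)\le A_{k+1}(x^2)
\le A_{k+1}\bigl(A_{k+2}(m-1+h)\bigr).$$
The last number is $A_{k+2}(m+h)$.
\qed

\begin{prop}\label{prop:reduction}
Let $c>0$. Suppose that for each $k\ge3$, with $h=k^2$, there is a
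family consisting of $M$ segments that make at least $ck$ visits each
and at most $2M/k$ other segments, where $1\le M\le F_k(2)$. Then
$$\Seg(n)\ge c\,n\alpha(n)-O(n).$$
The same holds for cubics and $\Cub(n)$.
\end{prop}

\head{Proof:}
Let $n$ be large, and put $k=\alpha(n)-4$. Since
$k^2+2\le2^{k+2}\le A_{k+3}(k+2)$, Lemma~\ref{lem:size} gives
$$M^2\le A_{k+2}(k^2+2)\le A_{k+3}(k+3)<n.$$
The family has $n_0\le(1+2/k)M$ functions. By Lemma~\ref{lem:copies},
there are $n$ functions whose envelope has complexity at least
$$ckM\Bigl(\frac n{n_0}-1\Bigr)\ge c(k-2)n-ck\sqrt n .$$
This is $c\,n\alpha(n)-O(n)$.
\qed

\section{Fans of segments}\label{sec:segments}

In this section we prove Theorem~\ref{thm:segments}. Given $A\ge1$, call
real numbers $K_1<\dots<K_a$ \emph{$A$-graded} if
$$K_{j+1}-K_j>A(K_j-K_{j-1})\qquad\text{for }1<j<a.$$
An $A$-graded \emph{left fan} of size $a$, in a family of segments,
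consists of a point $P$ and $a$ segments with left endpoint $P$ whose
slopes are $A$-graded. We call $P$ the \emph{apex}. We require that any
other segment meeting the vertical line through $P$ meet it strictly
above $P$. The size $a=0$ is allowed. A \emph{right fan} is the mirror
image of a left fan under $t\mapsto-t$.

\begin{defn}
An $A$-graded \emph{frame} of level $k$ and type $(a,b)$ is a finite
family of segments, divided into \emph{members} and \emph{spacers},
together with finitely many $A$-graded left fans of size $a$ and right
fans of size $b$, such that:
\begin{enumerate}
\item the fans consist of members, and their apexes lie on distinct
vertical lines;
\item each member belongs to one left fan and one right fan;
\item each member makes $2k$ visits; and
\item if there are $M$ members, there are at most $2kM/h$ spacers.
\end{enumerate}
We regard the marks of these visits as part of the frame.
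\end{defn}

\begin{theorem}\label{thm:frames}
Let $A\ge1$. Suppose that $k=0$ and $a,b\ge1$, or that $k\ge1$ and
$a,b\ge0$ with $a+b\ge1$. Then there is an $A$-graded frame of level $k$
and type $(a,b)$ with at most $F_k(a+b)$ fans. It has a left fan if
$b\ge1$ and a right fan if $a\ge1$. When $k\ge1$, it has at least $h$
fans of the stated kind in each case.
\end{theorem}

The geometry of the proof is contained in the following operation on a
single fan.

\begin{lem}\label{lem:surgery}
Let $U$ be an $A$-graded frame with $p\ge1$ left fans. There is an
$A^*\ge1$ with the following property. Suppose a family of segments has
an $A^*$-graded left fan with apex $P$ and segments $b_1,\dots,b_p$, in
order of increasing slope. In any neighborhood of $P$ we can insert an
affine copy of $U$ and one spacer, and move the left endpoint of $b_i$
to the $i$th left apex of the copy, so that:
\begin{enumerate}
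\item the marks and the right fans of the copy remain valid;
\item the $i$th left fan of the copy, with $b_i$ added, is an $A$-graded
left fan;
\item each $b_i$ is exposed at a point between the copy and the spacer,
and is covered by the spacer further to the right.
\end{enumerate}
\end{lem}

\head{Proof:}
We may assume that $U$ and its apexes lie over $0<t<1$. Write its left
apexes as $(\sigma_i,y_i)$, with $\sigma_1<\dots<\sigma_p$. After
multiplying the vertical coordinate by a small positive number, we have
two further properties:
\begin{itemize}
\item[(i)] all slopes in $U$ have absolute value less than $1/(8A)$;
\item[(ii)] if $(t,y)$ is an apex, or a point of a segment over a mark,
and $t>\sigma_i$, then $y<y_i+\frac12(t-\sigma_i)$.
\end{itemize}
Put $z_i=\sigma_i-y_i$. These numbers are increasing by (ii). Choose
$A^*\ge1$ to exceed all ratios $(z_{i+1}-z_i)/(z_i-z_{i-1})$.

Let $K_i$ be the slope of $b_i$. In an auxiliary plane with coordinates
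$(X,Y)$, consider the lines $\ell_i(X)=K_iX-z_i$. The lines $\ell_i$ and
$\ell_{i+1}$ cross at
$$X_i=\frac{z_{i+1}-z_i}{K_{i+1}-K_i},$$
and our choice of $A^*$ gives $X_1>\dots>X_{p-1}>0$. Put $X_0=\infty$
and $X_p=0$. Then $\ell_i$ is strictly the lowest of the lines on
$(X_i,X_{i-1})$. Choose a point $\xi_i$ in this interval. Choose also a
short horizontal segment $S$, to the right of $\xi_1$ and below all the
lines.

Map $U$ into this plane by
$$\Psi(t,y)=(t/D,\ y-t),$$
where $D$ is large. This map preserves vertical order and gradings. Let
$R_i$ be the rightward ray of slope $K_i$ starting at
$\Psi(\sigma_i,y_i)=(\sigma_i/D,-z_i)$. Its supporting line tends to
$\ell_i$ as $D\to\infty$. For large $D$, therefore, $\Psi(U)$ lies to
the left of $\xi_p$, the ray $R_i$ is exposed at $\xi_i$, and all the
rays pass above $S$.

The ray $\Psi^{-1}(R_i)$ has slope $1+K_i/D$, which we may assume
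exceeds $1/2$. By (ii), it passes above all later apexes of $U$ and
disturbs no mark. By (i), its slope exceeds every slope in $U$ by more
than $3/8$, while two slopes in $U$ differ by less than $1/(4A)$. Adding
it to the $i$th left fan thus gives an $A$-graded fan. Fix such a $D$.
The picture formed by $\Psi(U)$, the rays $R_i$ and the spacer $S$
satisfies (1)--(3).

Now transfer $\Psi(U)$ and $S$ to the original plane by
$(X,Y)\mapsto P+\delta(X,Y)$. Join the $i$th left apex to the right
endpoint of $b_i$. As $\delta\to0$, the slope of this segment tends to
$K_i$, so in the coordinates $(X,Y)$ it converges to $R_i$ on bounded
sets. Every other segment of the original family either misses the
vertical line through $P$ or meets it strictly above $P$. Over a bounded
range of $X$ it is therefore eventually absent or arbitrarily high. The
conclusions hold for all small $\delta$.
\qed

\head{Proof:} \emph{(of Theorem~\ref{thm:frames}).}
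We use induction on $k$ and, for fixed $k$, on $a+b$, proving the
statement for all $A$ at once.

\step{The initial frames.}
For $k=0$, take the points of the parabola $y=t^2$ with abscissae
$$u_j=-(A+2)^j\quad(1\le j\le b),\qquad v_i=(A+2)^i\quad(1\le i\le a).$$
The members are the $ab$ chords joining a point of the first kind to one
of the second, and there are no spacers. A chord lies strictly above the
parabola between its endpoints, and its slope is $u_j+v_i$. We obtain
$b$ left fans and $a$ right fans, all $A$-graded. Their number is
$F_0(a+b)$.

For $k\ge1$ and $a=0$, take $h$ empty left fans and no segments. For
$k\ge1$ and $b=0$, take $h$ empty right fans.

\step{The inductive step.}
Let $k,a,b\ge1$. By induction there are $A$-graded frames $U$ and $V$ of
level $k$ and of types $(a-1,b)$ and $(a,b-1)$. Let $p$ be the number of
left fans of $U$ and $q$ the number of right fans of $V$. Then
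$p,q\ge h$. Choose $A^*$ large enough for Lemma~\ref{lem:surgery} to
apply to $U$ and for its mirror image to apply to $V$. Let $W$ be the
$A^*$-graded frame of level $k-1$ and type $(p,q)$ given by induction.

Insert a copy of $U$ at each left fan of $W$, and a copy of $V$ at each
right fan. We treat the fans one at a time. At each stage we take the
neighborhood so small that all existing marks and all other fans remain
valid. This is possible because no mark or other apex lies on the
vertical line through the apex being treated, and because the conditions
to be preserved are finitely many strict inequalities.

The members of the result are those of $W$ and of the copies. Its fans
are those of the copies. In a copy of $U$ the left fans have grown from
size $a-1$ to size $a$, and the right fans have size $b$. The symmetric
statement holds in a copy of $V$. So the result has type $(a,b)$, and it
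has at least $h$ fans of each kind.

Members of the copies keep their $2k$ visits. A member of $W$ keeps its
$2k-2$ visits and gains one near each end, by
Lemma~\ref{lem:surgery}(3).

Suppose $W$ has $M^*$ members. It has $M^*/p+M^*/q\le2M^*/h$ fans, and
we added one spacer for each. Together with the spacers of $W$, this
makes at most $2kM^*/h$ spacers outside the copies. Each copy satisfies
the required bound on spacers, so the whole family does too.

Finally, put $x=F_k(a+b-1)$. Each copy has at most $x$ fans, and $W$ has
at most $F_{k-1}(p+q)\le F_{k-1}(2x)$ fans. By \eqref{eq:F}, the total is
at most $F_k(a+b)$.
\qed

\head{Proof:} \emph{(of Theorem~\ref{thm:segments}).}
For $k\ge3$ and $h=k^2$, take the frame of level $k$ and type $(1,1)$
given by Theorem~\ref{thm:frames}. The number $M$ of members equals the
number of left fans, so $1\le M\le F_k(2)$. Each member makes $2k$
visits, and there are at most $2M/k$ spacers.
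Proposition~\ref{prop:reduction} gives $\Seg(n)\ge2n\alpha(n)-O(n)$. The
upper bound follows from $\Seg(n)\le\lambda_3(n)$ and \eqref{eq:upper}.
\qed

\section{Fans of cubics}\label{sec:cubics}

In this section we prove Theorem~\ref{thm:cubics}. All functions are
cubics, and we compare them only for $t>0$. Put $\theta_j=4^{-j}$.

By \emph{data of length $m$} we mean positive numbers $w_1,\dots,w_m$
and $G$ with
$$w_{j+1}\ge100\,w_j,\qquad G\ge100\cdot4^m .$$
We write $\kappa=w_m$, and put $\kappa=0$ if $m=0$.

Our families consist of \emph{bases}, one of which is the zero function,
and \emph{members}. The members are partitioned into \emph{fans}. A fan
has a time $s>0$, a base $g$, and $m$ members $f_1,\dots,f_m$. Its
\emph{window} is $[s/G,s]$, and different fans must have disjoint
windows. Several fans may have the same base.

Until the end of the proof we ignore a member to the left of its window.
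Thus a member of a fan with time $s$ is \emph{present} at $t$ if
$t\ge s/G$, while bases are always present. A \emph{raising} of the
family is obtained by adding to each member $f_j$ of each fan a constant
in the interval
\begin{equation}\label{eq:raising}
\bigl[\,0,\ w_j\theta_j^2s^2/100\,\bigr].
\end{equation}
The largest raising will eventually hide each member where it is not
present.

\begin{defn}
Such a family is a \emph{system} of level $k$ if the following hold for
every fan, with time $s$, base $g$ and members $f_1,\dots,f_m$.
\begin{itemize}
\item[(C1)] We have $g=a_0+a_2t^2+a_3t^3$, where
$$0\le a_0\le2\kappa(s/G)^2,\qquad |a_2|\le2\kappa,\qquad
|a_3|\,s\le2\kappa .$$
\item[(C2)] We have $f_j=g+w_j(-\theta_jst+u_jt^2+v_jt^3)$, where
$$|u_j-1|\le0.1,\qquad |v_j|\,s\le0.1 .$$
\item[(C3)] On the window, every other base and every member of an
earlier fan is strictly above $g$.
\item[(C4)] Every base is at least $-2\kappa t^2$ for $t>0$, and each
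$f_j$ is at least $-2\kappa t^2$ for $t\ge s$.
\item[(C5)] For each $f_j$ there are times
$$\theta_js/2=t_0<s=t_0'<t_1<t_1'<\dots<t_k<t_k'$$
such that, after any raising, $f_j$ is strictly the lowest present
function at each $t_r$ and is strictly above some base at each $t_r'$.
\end{itemize}
\end{defn}

\begin{theorem}\label{thm:systems}
Let $k,m\ge0$ with $k+m\ge1$. For any data of length $m$ there is a
system of level $k$ with $N$ fans, where $1\le N\le F_k(m)$. If $k=0$,
it has one base. If $k\ge1$, then $N\ge h$ and it has at most $(kM+N)/h$
bases, where $M=mN$ is the number of members.
\end{theorem}

We first show that the initial visit in (C5) is automatic.

\begin{lem}\label{lem:first}
Conditions {\rm(C2)} and {\rm(C3)} imply the assertions of {\rm(C5)} at
$t_0$ and $t_0'$. In a system, no time $t_r$ with $r\ge1$ lies in a
window.
\end{lem}

\head{Proof:}
For $0<t\le s$, condition (C2) gives
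\begin{equation}\label{eq:pinch}
w_j(0.8\,t^2-\theta_jst)\le f_j-g\le w_j(1.2\,t^2-\theta_jst).
\end{equation}
The time $t_0=\theta_js/2$ lies in the window. At that time, after any
raising,
$$f_j-g\le(0.3-0.5+0.01)\,w_j\theta_j^2s^2=-0.19\,w_j\theta_j^2s^2 .$$
If $i<j$, then $w_i\theta_i\le w_j\theta_j/25$, so
$f_i-g\ge-0.02\,w_j\theta_j^2s^2$ there. If $i>j$, then
$\theta_is<0.8\,t_0$, so $f_i>g$ there. The remaining present functions
are at least $g$, by (C3). Hence $f_j$ is strictly lowest at $t_0$. At
$t_0'=s$, inequality \eqref{eq:pinch} gives $f_j>g$.

A time $t_r$ with $r\ge1$ exceeds $s$. It cannot lie in the window of a
later fan, because there $f_j$ is above the base of that fan.
\qed

\head{Proof:} \emph{(of Theorem~\ref{thm:systems}).}
We use induction on $k$ and, for fixed $k$, on $m$, proving the
statement for all data at once.

For $k=0$, take the single base $0$ and one fan, with time $1$ and
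members $w_j(t^2-\theta_jt)$. Conditions (C1)--(C4) are immediate, and
Lemma~\ref{lem:first} gives (C5). For $k\ge1$ and $m=0$, take the single
base $0$ and $h$ empty fans with disjoint windows.

Now let $k,m\ge1$. Multiplying all functions by a positive constant
multiplies all the $w_j$ by that constant, so we may assume $w_m=1$.

\step{The inner system.}
Let $U$ be the system of level $k$ with data $(w_1,\dots,w_{m-1};G)$
given by induction. Its value of $\kappa$ is at most $0.01$. Let its
fans have times $\sigma_1<\dots<\sigma_p$ and bases $g_1,\dots,g_p$. Put
$\tau_-=\sigma_1/G$, and choose $\tau_+$ larger than $\sigma_p$ and than
all the times in (C5) for $U$. Define
$$q(t)=\frac{\tau_-^2}{100}-t^2+\frac{t^3}{100\,\tau_+},
\qquad J=[\tau_-/20,\ 200\,\tau_+].$$
For $t>0$ we have
\begin{equation}\label{eq:q}
q\ge-t^2\ \text{ everywhere},\qquad
q\le-0.98\,t^2\ \text{ on }[\tau_-,\tau_+],\qquad
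q\ge t^2\ \text{ off }J .
\end{equation}

\step{The outer system.}
Choose $\eta>0$ so small that
$$w_i^*:=\frac{\eta\,\theta_m\sigma_i}{\theta_i}\le0.01
\quad(1\le i\le p),\qquad 200\,\eta\tau_+<\frac{\theta_p}{2}.$$
Then choose $G^*\ge100\cdot4^p$ with $1/G^*<\eta\tau_-/20$. The windows
of $U$ are disjoint, so $w_{i+1}^*/w_i^*>4G\ge100$. Thus
$(w_1^*,\dots,w_p^*;G^*)$ are data of length $p$. Let $W$ be the system
of level $k-1$ with these data given by induction. Its value of $\kappa$
is also at most $0.01$.

\step{Inserting the copies.}
Consider a fan of $W$, with time $s$, base $B$ and members
$b_1,\dots,b_p$. Put $\rho=\eta s$. By our choices, the interval
$\rho J$ lies in the window of this fan and to the left of
$\theta_ps/2$. In particular, the intervals $\rho J$ for different fans
of $W$ are disjoint. For each function $f$ of $U$, define
$$\hat f(t)=B(t)+\rho^2\,(q+f)(t/\rho).$$
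These functions form the \emph{copy} of $U$ at this fan. For
$1\le i\le p$ put
$$\hat s_i=\rho\sigma_i,\qquad d_i=\hat g_i(0)-B(0).$$
From the definition of $w_i^*$, and from (C1) for $U$, we have
\begin{equation}\label{eq:match}
w_i^*\theta_is=\theta_m\hat s_i,\qquad
0\le d_i\le0.03\,(\hat s_i/G)^2 .
\end{equation}

We make a new fan with time $\hat s_i$ and base $\hat g_i$. Its first
$m-1$ members are the copies of the members of the $i$th fan of $U$. Its
last member is $b_i+d_i$.

Do this for every $i$ and every fan of $W$. The bases of the new family
are the bases of $W$ and the copies of the bases of $U$. Its fans are
the new fans, whose windows are disjoint. From now on presence refers to
the new family. Note that $b_i+d_i$ becomes present later than $b_i$ did
in $W$.

\step{Two comparisons.}
Keeping the notation for one fan of $W$, we claim the following.
\begin{itemize}
\item[{\bf I.}] If $t\notin\rho J$ and $\hat f$ is present at $t$, then
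$\hat f(t)>B(t)$.
\item[{\bf II.}] If $\rho\tau_-\le t\le\rho\tau_+$, then every present
function outside this copy is strictly above $\hat0$ at $t$. The only
possible exception is $b_i+d_i$, when $t$ lies in its own new window.
\end{itemize}

For {\bf I}, either $f$ is a base, or it is a member and $t/\rho$ is to
the right of all windows of $U$. In both cases (C4) for $U$ and
\eqref{eq:q} give $\hat f-B\ge0.98\,t^2$.

For {\bf II}, we have $\hat0\le B-0.98\,t^2$ by \eqref{eq:q}. The bases
of $W$ and the members coming from earlier fans of $W$ are at least $B$,
by (C3) for $W$. Members coming from later fans of $W$ are not present.
Present functions in other copies are above a base of $W$, by {\bf I},
and hence above $B$. Finally, \eqref{eq:pinch} for $W$ and
\eqref{eq:match} give
\begin{equation}\label{eq:after}
b_i\ge B-\theta_m\hat s_it\ge B-t^2/4
\qquad\text{for }\hat s_i\le t\le s .
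\end{equation}
This proves {\bf II}. We now check (C1)--(C5), with $\kappa=1$, for the
new fan with time $\hat s_i$.

\step{Conditions {\rm(C1)} and {\rm(C2)}.}
The base $\hat g_i$ is the sum of $B$ and the rescalings of $q$ and
$g_i$, none of which has a linear term. Since $s/G^*\le\hat s_i/G$ and
$\hat s_i\le s$, its coefficients satisfy
$$0\le a_0\le0.05\,(\hat s_i/G)^2,\qquad |a_2|\le1.04,\qquad
|a_3|\,\hat s_i\le0.05 .$$
This gives (C1).

Condition (C2) is invariant under the rescaling and under adding the
same function to a base and its members. It therefore holds for the
first $m-1$ members. For the last member,
$$b_i+d_i-\hat g_i=(b_i-B)-\bigl(\rho^2(q+g_i)(t/\rho)-d_i\bigr).$$
There is no constant term, and by \eqref{eq:match} the linear
coefficient is $-\theta_m\hat s_i$. The quadratic coefficient $u$ and
the cubic coefficient $v$ satisfy
$$|u-1|\le1.1\,w_i^*+0.02<0.1,\qquad
|v|\,\hat s_i\le0.1\,w_i^*+0.01+0.02<0.1 .$$
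Since $w_m=1$, this is (C2).

\step{Conditions {\rm(C3)} and {\rm(C4)}.}
On the $i$th window of $U$ we have $g_i\le0$, because $0$ is a base of
$U$. So $\hat g_i\le\hat0$ on the new window. Condition (C3) now follows
from (C3) for $U$ for functions in the same copy, and from {\bf II} for
all the others.

The bases of $W$ are at least $-0.02\,t^2$. By \eqref{eq:q} and (C4) for
$U$, each $\hat f$ is at least $-1.04\,t^2$ in the required range. For
$b_i+d_i$, use \eqref{eq:after} when $\hat s_i\le t\le s$, and (C4) for
$W$ when $t\ge s$. This proves (C4).

\step{Condition {\rm(C5)}.}
Lemma~\ref{lem:first} supplies $t_0$ and $t_0'$ for every member.

Let $\hat f$ be a copied member. A raising of the new family induces a
raising of $U$ in each copy. The times $t_1,\dots,t_k$ for $f$ lie in
$[\tau_-,\tau_+]$ and outside all windows of $U$. At these times the
raised $f$ is strictly lowest among the present functions of $U$, and in
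particular is below $0$. By {\bf II}, the raised $\hat f$ is strictly
the lowest present function at $\rho t_1,\dots,\rho t_k$. At each
$\rho t_r'$ it is still above a base.

Now consider $b_i+d_i$. By \eqref{eq:raising} and \eqref{eq:match}, the
total constant added to $b_i$ after a raising is nonnegative and at most
$$0.03\,(\hat s_i/G)^2+\frac{\theta_m^2\hat s_i^2}{100}
\le\frac{\theta_m^2\hat s_i^2}{50}
=\frac{(w_i^*\theta_is)^2}{50}
\le\frac{w_i^*\theta_i^2s^2}{100}.$$
So every raising of the new family induces a raising of $W$.

In $W$, condition (C5) gives $k$ pairs of times for $b_i$, all greater
than $\hat s_i$. The first time at which it is lowest is $\theta_is/2$,
which lies in the window of its fan in $W$, to the right of $\rho J$. By
Lemma~\ref{lem:first}, the others lie in no window of $W$. So none lies
in the interval $\rho J$ of any fan. By {\bf I}, all present copied
functions are above bases of $W$ at these times. Thus the raised
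$b_i+d_i$ is still strictly the lowest present function there. At the
second time of each pair it is still above a base. Adding the new pair
$t_0,t_0'$ gives the required $k+1$ pairs.

\step{Counting.}
Suppose $W$ has $N^*$ fans and $M^*=pN^*$ members. The new system has
$N=pN^*$ fans. Since $h\le p\le F_k(m-1)$ and
$1\le N^*\le F_{k-1}(p)$, we have $h\le N\le F_k(m)$.

The system $W$ has at most $kM^*/h$ bases. For $k=1$ this holds because
it has one base and $M^*\ge h$. For $k\ge2$ it follows from the
inductive bound and $N^*\le M^*$. If $U$ has $M_U$ members, the new
system has $M=M^*+N^*M_U$ members and at most
$$\frac{kM^*}{h}+N^*\,\frac{kM_U+p}{h}=\frac{kM+N}{h}$$
bases. This completes the induction.
\qed

\head{Proof:} \emph{(of Theorem~\ref{thm:cubics}).}
For $k\ge3$ and $h=k^2$, take the system of level $k$ given by
Theorem~\ref{thm:systems} for $m=1$, $w_1=1$ and $G=400$. Apply the
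largest raising. For a fan with time $s$, base $g$ and member $f_1$,
inequality \eqref{eq:pinch} gives
$$f_1+\frac{\theta_1^2s^2}{100}-g
\ge\frac{\theta_1^2s^2}{100}-\theta_1st+0.8\,t^2>0
\qquad\text{for }0<t\le\frac sG=\frac{\theta_1s}{100}.$$
Wherever a member is not present, then, it lies above a base. It follows
from (C5) that in the resulting family of cubics each member makes $k+1$
visits.

There are $M=N\le F_k(2)$ members and at most $(k+1)M/k^2\le2M/k$ bases.
Proposition~\ref{prop:reduction} gives $\Cub(n)\ge n\alpha(n)-O(n)$. The
upper bound follows from $\Cub(n)\le\lambda_3(n)$ and \eqref{eq:upper}.
\qed

\section{Linear differential equations}\label{sec:ode}

On a short interval, the solutions of any equation of order four
approximate all cubics. This lets us transfer
Theorem~\ref{thm:cubics}.

\head{Proof:} \emph{(of Theorem~\ref{thm:ode}).}
Fix a point $x_0$ of the interval. By prescribing initial values, choose
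solutions $y_0,\dots,y_3$ with
$$y_r(x_0+x)=x^r+O(x^4)\qquad\text{as }x\to0 .$$
For $\epsilon>0$, associate to a cubic $f(t)=\sum_{r=0}^3a_rt^r$ the
solution
$$y_f=\sum_{r=0}^3a_r\epsilon^{-r}y_r .$$
Then $y_f(x_0+\epsilon t)\to f(t)$ as $\epsilon\to0$, uniformly for $t$
in a bounded interval.

Take $n$ cubics whose envelope has complexity $\Cub(n)$. This complexity
is certified by strict inequalities at finitely many points $t_i$. For
small $\epsilon$, the associated solutions satisfy the same inequalities
at the points $x_0+\epsilon t_i$. Their envelope therefore has
complexity at least $\Cub(n)$.
\qed

\end{document}
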